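\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{intthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Symp}{\mathrm{Symp}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Infinitely many disjoint Lagrangian spheres]{Infinitely many disjoint Lagrangian spheres in Calabi--Yau manifolds}
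\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every odd $n\ge 3$ we exhibit a simply connected Calabi--Yau $n$-fold and a K\"ahler form for which it contains infinitely many pairwise disjoint Lagrangian spheres. This answers in the negative the question whether the number of such spheres in a closed symplectic manifold is bounded. The symplectic mapping class group of these manifolds contains $\bZ\wr\bZ$, and for $n\geq 5$ it is not residually finite.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Context}
Holomorphic curves with boundary attach algebraic structures to a Lagrangian submanifold of a closed symplectic manifold. Hirschi and Hugtenburg, \cite{HH25}, construct global Kuranishi charts for the moduli spaces of such curves in all genera. In \cite{HH26} they use them to extend the Fukaya algebra of a Lagrangian to an open-closed field theory, with the aim of recovering Gromov--Witten invariants from the Fukaya category. The input of any such theory is a supply of Lagrangians, and the most basic ones are spheres. In a Calabi--Yau manifold of complex dimension at least $3$, a Lagrangian sphere is automatically graded, unobstructed and rigid. It defines a spherical object of the Fukaya category and a Dehn twist. Disjoint spheres define orthogonal objects and commuting twists, and in dimension $3$ they are the input of a conifold transition. It has not been known whether this supply can be infinite.

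\begin{question}
Given a closed symplectic manifold $(X^{2n},\omega)$ with $n\geq 2$, is there a bound on the number of pairwise disjoint Lagrangian spheres in $X$?
\end{question}

If $n$ is even, a Lagrangian sphere has self-intersection $\pm2$, so the Betti number $b_n(X)$ is such a bound. If $n$ is odd, the intersection form gives no information. The question arises from the work of Smith, Thomas and Yau on conifold transitions, \cite{STY02,ST03}, and its version for open manifolds is the subject of \cite{Sei14}. See \cite{Smi15} for a survey of the surrounding problems.

It has been approached from two sides. Seidel, \cite{Sei14}, obtained upper bounds in Liouville manifolds which admit a dilation, by refining the intersection form. Ganatra and Pomerleano, \cite{GP21}, extended this to further affine varieties. In the other direction, large finite configurations are known. Smith, Thomas and Yau construct spheres in fibre products of elliptic surfaces, \cite{STY02}. Mak and Ruddat, \cite{MR20}, use tropical curves to find more than $300$ disjoint Lagrangian rational homology spheres in a mirror quintic. Mirror symmetry hints that no bound should exist, because a general quintic threefold contains infinitely many rigid rational curves by a theorem of Clemens, \cite{Cle83}.

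For Lagrangian tori the situation is understood much better. Tori move in disjoint continuous families. Bro\'ci\'c--Shelukhin, \cite{BS24}, and Schmitz, \cite{Sch24}, use irrational parameters to find tori which are disjoint from all their iterates under a Hamiltonian diffeomorphism. A sphere has no such parameters, and it meets every Lagrangian sphere that is $C^1$-close to it.

\subsection{Main results}
Fix $m\geq1$ and rational elliptic surfaces $\pi_j\colon E_j\to\bP^1$, $0\le j\le m$, each with twelve nodal fibres. Let
\[X\subset E_0\times\dots\times E_m\]
be a smooth anticanonical divisor. It is a simply connected Calabi--Yau manifold of complex dimension $n=2m+1$, see Lemma~\ref{lem:CY}. For $m=1$ it is Schoen's threefold $E_0\times_{\bP^1}E_1$, \cite{Sch88}.

Let $F$ be the fibre class of a rational elliptic surface $E$ and let $F^\perp\subset H_2(E;\bZ)$ be its orthogonal complement, a lattice of rank $9$. We call a K\"ahler form on $E$ \emph{generic} if its period map $F^\perp\to\bR$ is injective. This excludes countably many hyperplanes in the K\"ahler cone. Fix generic K\"ahler forms $\kappa_j$ on $E_j$, let $\sigma$ be the Fubini--Study form of area $1$, and equip $X$ with the K\"ahler form
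\[\Omega_K:=\sum_{j=0}^m(\kappa_j+K\pi_j^*\sigma)|_X .\]

\begin{intthm}\label{thm:spheres}
The following holds for every odd $n\geq 3$.
\begin{enumerate}[label=\alph*),leftmargin=20pt,ref=\alph*]
\item\label{i:infinite} For all sufficiently large $K$ there are a Lagrangian sphere $S\subset (X,\Omega_K)$ and a symplectomorphism $\Psi$ of $(X,\Omega_K)$ such that the spheres $S_k:=\Psi^k(S)$, $k\in\bZ$, are pairwise disjoint.
\item\label{i:integral} For every $k$, the variety $X$ carries an integral K\"ahler form for which it contains $k$ pairwise disjoint Lagrangian spheres.
\end{enumerate}
\end{intthm}

\noindent
Thus the answer to the Question is negative in every dimension in which topology allows it to be. In particular, the Fukaya category of $(X,\Omega_K)$ contains an infinite orthogonal family of spherical objects that are represented by disjoint spheres.

The proof uses no holomorphic curves. The sphere $S$ is the boundary of a product of Lefschetz thimbles $D_j\subset E_j$. For $m=1$ this is the construction of \cite{STY02}. We move $X$ into a position where every point of $S$ has one coordinate near the boundary of one of the thimbles. It then suffices to separate these boundaries, however often the thimbles themselves intersect. The boundaries are circles in a torus, and we separate them by an irrational translation that occurs in the holonomy of $\pi_j$.

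\begin{remark}
The irrationality of $[\Omega_K]$ is essential to this argument, and the form in Theorem~\ref{thm:spheres}\eqref{i:integral} depends on $k$. We do not answer the Question for a fixed integral symplectic form, nor its analogue for Liouville manifolds.
\end{remark}

\subsection{Applications}
From now on $K$, $S$ and $\Psi$ are those constructed in the proof of Theorem~\ref{thm:spheres}\eqref{i:infinite}.

\subsubsection{Symplectic mapping class groups}
The mapping class group of a surface is residually finite, \cite{Gro74}, and its solvable subgroups are virtually abelian of bounded rank, \cite{BLM83}. Sheridan and Smith, \cite{SS20}, showed that the symplectic Torelli group of a K3 surface can be infinitely generated. The next result shows that both classical properties fail for Calabi--Yau manifolds. Write $\tau_L$ for the Dehn twist in a Lagrangian sphere $L$.

\begin{intthm}\label{thm:mcg}
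Let $G=\pi_0\Symp(X,\Omega_K)$.
\begin{enumerate}[label=\alph*),leftmargin=20pt,ref=\alph*]
\item\label{i:wreath} The classes of $\tau_S$ and $\Psi$ generate a subgroup of $G$ isomorphic to $\bZ\wr\bZ$.
\item\label{i:smooth} The kernel of $G\to\pi_0\Diff(X)$ contains a free abelian group of infinite rank.
\item\label{i:rf} If $n\geq5$, then $G$ has a finitely generated subgroup which is not residually finite. In particular, $G$ is neither residually finite nor linear over any field.
\end{enumerate}
\end{intthm}

\subsubsection{Conifold transitions}
Fine and Panov, \cite{FP13}, constructed simply connected symplectic $6$-manifolds with $c_1=0$ and arbitrarily large Betti numbers. We obtain infinitely many topological types from a single K\"ahler threefold, each by one conifold transition.

\begin{intthm}\label{thm:conifold}
Let $n=3$. For all sufficiently large $k$, the manifold $(X,\Omega_K)$ admits a symplectic conifold transition in $S_1,\dots,S_k$. The result is a closed simply connected symplectic manifold with $c_1=0$ and Euler characteristic $2k$.
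\end{intthm}

\section{Flat forms on rational elliptic surfaces}\label{sec:surfaces}

In this section $\pi\colon E\to\bP^1$ is a rational elliptic surface with twelve nodal fibres, $\kappa$ is a generic K\"ahler form and $A$ is the $\kappa$-area of a fibre. Let $U\subset\bP^1$ be the complement of the critical values $p_1,\dots,p_{12}$. Fix $z_0\in U$ and let $T$ be the fibre over it.

We use two classical facts. First, $\pi$ has a holomorphic section. Second, there is a distinguished system of vanishing paths $\gamma_1,\dots,\gamma_{12}$ from $z_0$ to $p_1,\dots,p_{12}$ whose vanishing cycles represent
\begin{equation}\label{eq:cycles}
b,\,a,\,b,\,a,\,\dots,\,b,\,a
\end{equation}
for a basis $a,b$ of $H_1(T;\bZ)$; see \cite[\S8.1]{GS99}. In particular, the monodromy group of $\pi$ is $\SL_2(\bZ)$.

Choose small disjoint closed discs $\Delta_i$ around the points $p_i$, such that $\Delta_i$ meets $\gamma_i$ in a radius and misses the other paths. Let $U_0$ be the complement of these discs.

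\subsection{Construction}
The section makes $E|_U$ a bundle of real tori. Locally on $U$ we therefore have positively oriented fibre coordinates $(x,y)\in\bR^2/\bZ^2$, unique up to $\SL_2(\bZ)$. Let $\cV$ be the local system on $U$ with fibres $H_1(\pi^{-1}(z);\bR)$. A closed $\cV$-valued $1$-form $\eta=(\eta_1,\eta_2)$ on $U$ defines a closed $2$-form
\[\beta_\eta:=A\,(dx-\eta_1)\wedge(dy-\eta_2)\]
on $E|_U$. This is a twisted version of the fibre part of a semi-flat metric, cf.\ \cite{GW00}.

Subtracting a local primitive of $\eta$ from $(x,y)$ gives local trivialisations in which $\beta_\eta=A\,dx\wedge dy$. We call them \emph{flat}. They define a flat connection on $E|_U$, whose holonomy along a loop $\ell$ at $z_0$ is an affine map
\begin{equation}\label{eq:holonomy}
T\to T,\qquad v\mapsto L(\ell)v+c(\ell).
\end{equation}
Here $L\colon\pi_1(U)\to\SL_2(\bZ)$ is the monodromy, and $c\colon\pi_1(U)\to\bR^2$ is a cocycle representing $[\eta]\in H^1(U;\cV)$ up to sign. A circle in a smooth fibre is \emph{straight} if it is a translate of a closed one-parameter subgroup. Parallel transport preserves straight circles.

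\begin{lemma}\label{lem:eta}
There is a form $\eta$ such that $\beta_\eta$ is cohomologous to $\kappa$ on $E|_U$. The class $[\eta]$ is not rational.
\end{lemma}

\begin{proof}
Since $H^2(U;\bR)=0$, the Leray spectral sequence gives a decomposition
\[H^2(E|_U;\bR)\cong\bR\oplus H^1(U;\cV),\]
where $\cV$ is identified with its dual by means of $dx\wedge dy$. The summands are the eigenspaces of fibrewise multiplication by $-1$, so the decomposition is defined over $\bQ$. The form $\eta_1\wedge\eta_2$ is pulled back from $U$ and thus exact. Hence $[\beta_\eta]=A\cdot(1,\pm[\eta])$, which proves the first claim.

The singular fibres are irreducible. By the exact sequence of the pair $(E,E|_U)$, the image of $H_2(E|_U;\bZ)$ in $H_2(E;\bZ)$ is therefore $F^\perp$. If $[\eta]$ were rational, all periods of $\kappa$ on $F^\perp$ would lie in $\bQ A$. This is impossible because $\kappa$ is generic.
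\end{proof}

\noindent
Fix such an $\eta$ and write $\beta=\beta_\eta$. Over a neighbourhood of $\Delta_i$, the surface $E$ is a Tate curve with smooth fibres $\bC^*/q^{\bZ}$. The unit circle in $\bC^*$ acts on it holomorphically and fixes the node. On the smooth fibres it acts by translations in the direction of the vanishing cycle, so it preserves $\beta$.

\begin{proposition}\label{prop:form}
For all sufficiently large $K$, there is a symplectic form $\omega$ on $E$ with the following properties.
\begin{enumerate}[label=\arabic*),leftmargin=20pt,ref=\arabic*]
\item\label{i:tame} It tames the complex structure and is cohomologous to $\kappa+K\pi^*\sigma$.
\item\label{i:flat} Over $U_0$ it equals $\beta+K'\pi^*\sigma$ for some $K'>0$.
\item\label{i:invariant} Over each $\Delta_i$ it is invariant under the circle action, and it is K\"ahler near the node.
\end{enumerate}
\end{proposition}

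\begin{proof}
Let $\kappa_i$ be the average of $\kappa$ under the circle action over a neighbourhood of $\Delta_i$. It is a K\"ahler form cohomologous to $\kappa$ there. Away from the singular fibre we can thus write $\beta-\kappa_i=d\theta_i$, and after averaging we may assume that $\theta_i$ is invariant. Let $\chi_i$ be the pullback of a function $\Delta_i\to[0,1]$ which vanishes near $p_i$ and equals $1$ near $\partial\Delta_i$. Define a closed form on $E$ by
\[\omega^\circ:=\begin{cases}\beta&\text{over }U_0,\\ \kappa_i+d(\chi_i\theta_i)&\text{over }\Delta_i.\end{cases}\]
On a fibre over $\Delta_i$ it restricts to $(1-\chi_i)\kappa_i+\chi_i\beta$, which is positive. Near the singular fibres it is K\"ahler. By compactness, $\omega^\circ+K'\pi^*\sigma$ tames the complex structure for all large $K'$.

On $E|_U$ we have $\omega^\circ=\beta-\sum_id\big((1-\chi_i)\theta_i\big)$, so $[\omega^\circ]-[\kappa]$ restricts to zero on $E|_U$. The kernel of this restriction is spanned by the duals of the singular fibres, that is, by $[\pi^*\sigma]$. Hence $[\omega^\circ]=[\kappa]+K_0[\pi^*\sigma]$ for some $K_0\in\bR$. We set $K':=K-K_0$ and $\omega:=\omega^\circ+K'\pi^*\sigma$.
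\end{proof}

\noindent
Over $U_0$, the symplectic connection of $\omega$ is the flat connection defined above. Let $\gamma$ be an embedded path which starts in $U_0$, stays there until it reaches some $\Delta_i$, and then runs along a radius to $p_i$. Its \emph{thimble} consists of the points over $\gamma$ whose parallel transport converges to the node. It is an embedded Lagrangian disc, and it meets each smooth fibre over $\gamma$ in a circle, \cite[\S16]{Sei08}.

\begin{lemma}\label{lem:straight}
A thimble meets the fibres over $U_0$ in straight circles.
\end{lemma}

\begin{proof}
Over $\Delta_i$, the circle action commutes with parallel transport and fixes the node, so it preserves the thimble. The vanishing circle over $\partial\Delta_i$ is therefore an orbit, and orbits are straight. Over $U_0$ parallel transport is affine.
\end{proof}

\subsection{Holonomy}

\begin{lemma}\label{lem:translation}
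There is a loop in $U_0$ based at $z_0$ whose holonomy is the translation by a vector $t\in\bR^2$ with $\det(a,t)\notin\bQ$.
\end{lemma}

\begin{proof}
Suppose that $c(\ell)\in\bQ^2$ for all $\ell\in\ker L$. Then $c$ descends to a cocycle $\bar c$ on $\SL_2(\bZ)$ with values in $(\bR/\bQ)^2$. As $-I$ is central, we have $\bar c(g)+g\bar c(-I)=\bar c(-I)-\bar c(g)$ for every $g$, that is,
\[\bar c(g)=(I-g)\,\tfrac12\bar c(-I).\]
So $\bar c$ is a coboundary and $c$ is cohomologous to a cocycle with values in $\bQ^2$. This contradicts Lemma~\ref{lem:eta}.

Hence the holonomy group contains the translation by some $t'\notin\bQ^2$. Conjugating, we see that it contains the translation by $gt'$ for every $g\in\SL_2(\bZ)$. One of the two coordinates of $t'$ is irrational, so $\det(a,gt')\notin\bQ$ for a suitable $g$. Finally, $U_0\hookrightarrow U$ is a homotopy equivalence.
\end{proof}

\noindent
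If $V\subset T$ is a straight circle in the class $\pm a$, it follows that the circles $V+kt$, $k\in\bZ$, are pairwise disjoint. We now realise the translation by a diffeomorphism of $E$.

\begin{proposition}\label{prop:psi}
There are an affine coordinate $w$ on $\bP^1$, centred at $z_0$ and with $N:=\{|w|\le2\}\subset U_0$, and a Hamiltonian diffeomorphism $\psi$ of $(E,\omega)$ such that
\[\psi(w,v)=(w,v+t)\]
in the flat trivialisation $\pi^{-1}(N)=N\times T$.
\end{proposition}

\begin{proof}
Let $\ell\colon[0,1]\to U_0$ be a smooth loop as in Lemma~\ref{lem:translation}. Embed $(U_0,K'\sigma)$ in the standard plane by an area-preserving map. If $N$ is a sufficiently small disc around $z_0$, its translates $N+\ell(s)-z_0$ lie in $U_0$. This motion is generated by linear Hamiltonians, which we cut off to obtain Hamiltonians $H_s$ with compact support in $U_0$. The time-one map of $H$ is the identity on $N$.

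In a flat trivialisation $\omega$ is a product form, by Proposition~\ref{prop:form}\eqref{i:flat}. So the Hamiltonian flow of $H_s\circ\pi$ is the horizontal lift of the flow of $H_s$. Let $\psi$ be its time-one map. Over $z\in N$ it is the holonomy along the translate of $\ell$ through $z$. By flatness, this is the translation by $t$. It remains to scale $w$ appropriately.
\end{proof}

\begin{definition}
A thimble $D$ is \emph{admissible} if its path starts at $w=\frac12$, follows the real axis to $w=2$ and does not return to $N$. By Lemma~\ref{lem:straight},
\[D\cap\pi^{-1}(N)=[\tfrac12,2]\times V\]
for a straight circle $V\subset T$, which we call the \emph{boundary circle} of $D$.
\end{definition}

\noindent
We may take $N$ to be as small as we like. After modifying the paths $\gamma_i$ near $z_0$, we may thus assume that they share the segment $[\frac12,2]$ and separate, in their given order, after leaving $N$. Their thimbles are then admissible, and the boundary circles have the classes \eqref{eq:cycles}.

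\section{Lagrangian spheres in anticanonical divisors}\label{sec:spheres}

We apply \S\ref{sec:surfaces} to each surface $E_j$ and obtain $\omega_j$, $w_j$, $t_j$ and $\psi_j$. We regard $w_j$ as a holomorphic map $E_j\to\bP^1$. Set
\[W:=E_0\times\dots\times E_m,\qquad \omega_W:=\omega_0\oplus\dots\oplus\omega_m.\]
The anticanonical divisors of $E_j$ are the fibres of $\pi_j$. The anticanonical divisors of $W$ are therefore the preimages of the hypersurfaces of multidegree $(1,\dots,1)$ in $(\bP^1)^{m+1}$.

\begin{lemma}\label{lem:CY}
The manifold $X$ is simply connected, has trivial canonical bundle and satisfies $H^p(X,\cO_X)=0$ for $0<p<n$.
\end{lemma}

\begin{proof}
The last two claims follow from the adjunction formula and the sequence $0\to K_W\to\cO_W\to\cO_X\to0$, because $W$ is rational.

The hypersurface $B\subset(\bP^1)^{m+1}$ underlying $X$ is smooth. It is simply connected: it is a rational curve if $m=1$, and the Lefschetz theorem applies if $m\geq2$. The map $X\to B$ has a section and is a torus bundle over a Zariski open subset. So $\pi_1(X)$ is generated by loops in the $m+1$ factors of a smooth fibre. If $m=1$, these are generated by vanishing cycles, and $X$ is simply connected. If $m\geq 2$, the general fibre of the projection which forgets two given factors of $W$ is a threefold of the kind just treated. So the loops in those two factors are contractible in $X$.
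\end{proof}

\subsection{A symplectic model}\label{subsec:model}
We replace $X$ by an isotopic symplectic submanifold of $W$, whose equation involves the point of $E_j$ only where $|w_j|<1$.

\begin{lemma}\label{lem:polynomial}
There are $\epsilon>0$ and a real polynomial $P(u_0,\dots,u_m)$, of degree one in each variable, with the following properties.
\begin{enumerate}[label=\arabic*),leftmargin=20pt,ref=\arabic*]
\item\label{i:real} On the cube $[0,2]^{m+1}$, all partial derivatives of $P$ are positive, $P(0)<0$, and $P(u)>0$ if some $u_j$ equals $2$.
\item\label{i:transverse} Let $B\subset(\bP^1)^{m+1}$ be the hypersurface of multidegree $(1,\dots,1)$ defined by $P$. For every $u\in B$ there is an index $j$ such that $|u_j|>\epsilon$ and the derivative of a local equation of $B$ in the $j$th variable is nonzero at $u$.
\end{enumerate}
Here $u_j=\infty$ is allowed.
\end{lemma}

\begin{proof}
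The first property is open and holds for $u_0+\dots+u_m-1$. By Bertini's theorem, a general hypersurface of multidegree $(1,\dots,1)$ is transverse to $\{u_i=0\text{ for all }i\in I\}$ for every subset $I\subset\{0,\dots,m\}$. A nonempty open set of real polynomials is Zariski dense, so we can arrange both conditions. Given $u\in B$, transversality for $I=\{i\mid u_i=0\}$ provides an index $j$ with $u_j\neq0$ and nonzero derivative. The existence of $\epsilon$ follows from the compactness of $B$.
\end{proof}

\noindent
Choose a smooth non-increasing function $f\colon[0,\infty)\to[0,1]$ which equals $1$ on $[0,\frac12]$, is positive on $[0,1)$ and vanishes on $[1,\infty)$. Define a smooth family of maps $\rho_s\colon\bP^1\to\bP^1$ by
\[\rho_s(w):=\frac{(1-s)\epsilon+s f(|w|)}{w},\qquad s\in[0,1].\]
The map $\rho_0$ is holomorphic, and $\rho_s$ is an orientation-preserving diffeomorphism for $s<1$. The map $\rho_1$ restricts to an orientation-preserving diffeomorphism $\{|w|<1\}\to\bP^1\setminus\{0\}$ and sends all other points to $0$. Set
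\[g_j^s:=\rho_s\circ w_j\colon E_j\to\bP^1,\qquad X_s:=(g_0^s\times\dots\times g_m^s)^{-1}(B)\subset W .\]

\begin{proposition}\label{prop:model}
The subset $X_1$ is a symplectic submanifold of $(W,\omega_W)$, and it is symplectomorphic to $(X,\Omega_K)$.
\end{proposition}

\begin{proof}
Use local holomorphic coordinates on the targets of the $g_j^s$, and let $P$ also denote a local equation of $B$. Then $X_s$ is locally the zero set of $R:=P(g_0^s,\dots,g_m^s)$. Functions on different factors of $W$ Poisson commute, so
\begin{equation}\label{eq:bracket}
\{\re R,\im R\}=\sum_{j=0}^m|\partial_jP|^2\,\{\re g_j^s,\im g_j^s\}.
\end{equation}

Since $\omega_j$ tames the complex structure, the bracket of the real and imaginary parts of a coordinate on the base of $\pi_j$ has a fixed sign, say positive, away from the nodes. The Jacobian of $\rho_s$ is nonnegative. Hence all terms in \eqref{eq:bracket} are nonnegative. Moreover, $\{\re g_j^s,\im g_j^s\}$ can vanish only at a node, where $|w_j|>2$, or at a point with $s=1$ and $|w_j|\geq1$. In both cases $|g_j^s|\le\epsilon$. By Lemma~\ref{lem:polynomial}\eqref{i:transverse}, the bracket \eqref{eq:bracket} is therefore positive along $X_s$.

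It follows that $dR$ has rank two along $X_s$ and that its kernel is symplectic. Thus the $X_s$ form a smooth family of closed symplectic submanifolds of $W$. By Moser's theorem, $X_1$ is symplectomorphic to $X_0$.

Now $X_0$ is a smooth anticanonical divisor. By Proposition~\ref{prop:form}\eqref{i:tame}, the restrictions of $\omega_W$ and of $\bigoplus_j(\kappa_j+K\pi_j^*\sigma)$ to $X_0$ are cohomologous and tame the same complex structure. So they are isotopic. Finally, the smooth anticanonical divisors form a connected family of complex submanifolds of $W$. A last application of Moser's theorem identifies $X_0$ with $(X,\Omega_K)$.
\end{proof}

\noindent
From now on we identify $(X,\Omega_K)$ with $X_1$ and write $g_j:=g_j^1$. The diffeomorphism $\psi_j$ preserves $\{|w_j|\le2\}$ and commutes with $w_j$ there, while $g_j$ vanishes on the complement of this set. Hence $g_j\circ\psi_j=g_j$, and
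\[\Psi:=(\psi_0\times\dots\times\psi_m)|_X\]
is a symplectomorphism of $X$.

\subsection{The spheres}
Given a tuple $\bD=(D_0,\dots,D_m)$ of admissible thimbles $D_j\subset E_j$, define
\[S(\bD):=X\cap(D_0\times\dots\times D_m).\]

\begin{lemma}\label{lem:sphere}
The set $S(\bD)$ is an embedded Lagrangian sphere in $X$. Each of its points $(e_0,\dots,e_m)$ satisfies $|w_j(e_j)|<1$ for some $j$.
\end{lemma}

\begin{proof}
Identify $D_j$ with the closed unit disc in such a way that $\pi_j|_{D_j}$ depends only on the radius. The function $h_j:=g_j|_{D_j}$ equals $f(w_j)/w_j$ over the real segment $[\frac12,1]$ and vanishes elsewhere. It is thus a non-decreasing function of the radius with values in $[0,2]$. It vanishes near the centre, equals $2$ on the boundary, and has positive derivative wherever it is positive.

The set $S(\bD)$ is the zero set of the \emph{real} function $Q:=P(h_0,\dots,h_m)$ on the polydisc $D_0\times\dots\times D_m\subset\bR^{2m+2}$. By Lemma~\ref{lem:polynomial}\eqref{i:real}, $Q$ is negative at the origin, positive on the boundary and non-decreasing along rays. At a zero of $Q$ some $h_j$ is positive, since $P(0)\ne0$. This proves the last claim, and it shows that the radial derivative of $Q$ is positive there. So each ray meets $S(\bD)$ exactly once, transversely, and radial projection is a diffeomorphism $S(\bD)\to S^{2m+1}$. The sphere is isotropic because the polydisc is Lagrangian in $W$.
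\end{proof}

\begin{lemma}\label{lem:disjoint}
Let $\bD$ and $\bD'$ be tuples of admissible thimbles with boundary circles $V_j$ and $V_j'$, and let $k\in\bZ$. If $V_j+kt_j$ is disjoint from $V_j'$ for every $j$, then $\Psi^k(S(\bD))$ is disjoint from $S(\bD')$.
\end{lemma}

\begin{proof}
Suppose $(e_0,\dots,e_m)$ lies in both spheres. By Lemma~\ref{lem:sphere}, there is an index $j$ with $|w_j(e_j)|<1$. Write $e_j=(w,v)$ in the flat trivialisation. As $e_j\in D_j'$, we have $v\in V_j'$. As $e_j\in\psi_j^k(D_j)$, Proposition~\ref{prop:psi} gives $v\in V_j+kt_j$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spheres}]
Let $D_j\subset E_j$ be the thimble of the path $\gamma_4$, and set $S:=S(D_0,\dots,D_m)$. By \eqref{eq:cycles}, the boundary circle $V_j$ lies in the class $\pm a$. By Lemma~\ref{lem:translation}, it is disjoint from $V_j+kt_j$ for all $k\neq0$. Lemma~\ref{lem:disjoint} shows that $\Psi^k(S)\cap S=\emptyset$ for $k\neq0$. This proves \eqref{i:infinite}.

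For \eqref{i:integral}, choose disjoint tubular neighbourhoods of $S_1,\dots,S_k$. Since $H^2(X,\cO_X)=0$, there are rational K\"ahler forms arbitrarily $C^\infty$-close to $\Omega_K$. As $H^2(S^n;\bR)=0$, such a form differs from $\Omega_K$ on these neighbourhoods by the differential of a small $1$-form. Moser's argument then produces a Lagrangian sphere for the new form in each neighbourhood. It remains to scale the form.
\end{proof}

\subsection{Conifold transitions}
We use the following result, \cite[Theorem~2.9]{STY02}. Suppose that disjoint Lagrangian spheres $L_1,\dots,L_k$ in a closed symplectic $6$-manifold satisfy a relation $\sum\lambda_i[L_i]=0$ in integral homology with all $\lambda_i\neq0$. Then one of the conifold transitions in these spheres is symplectic. The transition preserves the fundamental group and the condition $c_1=0$, and it raises the Euler characteristic by $2k$.

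\begin{proof}[Proof of Theorem~\ref{thm:conifold}]
Let $\sum_{i=0}^d c_i\xi^i$ be the characteristic polynomial of $\Psi_*$ on $H_3(X;\bQ)$. We have $c_0c_d\neq0$, and $\sum_ic_i[S_{l+i}]=0$ for every $l$. If $k\geq2d$, each of $S_1,\dots,S_k$ is the first or the last term of one of these relations that involves only $S_1,\dots,S_k$. A general integral combination of them has no zero coefficient, and a multiple of it holds in $H_3(X;\bZ)$. Finally, $\chi(X)=0$ because every fibre of $X\to\bP^1$ has a torus factor.
\end{proof}

\section{Dehn twists}\label{sec:twists}

\subsection{Floer cohomology of spheres}
We have $c_1(X)=0$ and $H^1(X;\bZ)=0$. So Lagrangian spheres and symplectomorphisms of $X$ admit gradings, \cite{Sei00}, and symplectic isotopies are Hamiltonian. Since $n\geq3$, Lagrangian spheres are spin and have $H^1=H^2=0$. They are thus unobstructed, and no choice of bounding cochain is involved. We recall what we need about their Floer cohomology.

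\begin{theorem}[\cite{FOOO09,Sei00,Oh11}]\label{thm:floer}
To graded Lagrangian spheres $L_0,L_1\subset X$ one associates a finite-dimensional $\bZ$-graded vector space $HF^*(L_0,L_1)$ over the Novikov field with the following properties.
\begin{enumerate}[label=\arabic*),leftmargin=20pt,ref=\arabic*]
\item\label{i:invariance} It is invariant under graded Hamiltonian isotopies of either sphere, and shifting the grading of one sphere shifts its degree. It has the same dimension as $HF^*(L_1,L_0)$.
\item\label{i:complex} If $L_0$ and $L_1$ are transverse, it is the cohomology of a complex generated by $L_0\cap L_1$, with a differential of degree $1$.
\item\label{i:shift} The Dehn twist $\tau_L$, with the grading that is trivial away from $L$, maps the graded sphere $L$ to $L[1-n]$.
\item\label{i:les} There is an exact triangle of homogeneous maps relating
\[HF^*(\tau_L(L_0),L_1),\qquad HF^*(L_0,L_1),\qquad HF^*(L,L_1)\otimes HF^*(L_0,L).\]
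\end{enumerate}
\end{theorem}

\noindent
Property \eqref{i:shift} is \cite[Lemma~5.7]{Sei00}. Property \eqref{i:les} is Seidel's exact sequence, proved for closed Calabi--Yau manifolds in \cite{Oh11}.

Suppose $L_0$ and $L_1$ intersect cleanly in a sphere of dimension $d\geq2$. Perturb by a Morse function with two critical points on that sphere, as in \cite{Poz99}. This gives two generators whose degrees differ by $d$, so the differential vanishes. Hence
\begin{equation}\label{eq:clean}
HF^*(L_0,L_1)\cong H^*(S^d)\quad\text{up to a shift.}
\end{equation}
In particular, $HF^*(L,L)\cong H^*(S^n)$.

\subsection{Commuting twists}
The following use of gradings is due to Seidel, \cite{Sei00}.

\begin{proof}[Proof of Theorem~\ref{thm:mcg}\eqref{i:wreath} and \eqref{i:smooth}]
The class $\tau_k:=\Psi^k\tau_S\Psi^{-k}\in G$ is represented by a Dehn twist supported in an arbitrarily small neighbourhood of $S_k$. The classes $\tau_k$ therefore commute, and we obtain a homomorphism $\bZ\wr\bZ\to G$. Suppose that a finite product
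\[\Phi=\Big(\prod_k\tau_k^{n_k}\Big)\Psi^r\]
is symplectically isotopic to the identity. Choose $l$ with $n_l=0$. Represent the twists that occur in $\Phi$ so that their supports are disjoint from each other and from $S_l$.

Then $\Phi(S_{l-r})=S_l$, so these two spheres are Hamiltonian isotopic. If $r\neq0$, they are also disjoint, which contradicts $HF^*(S_l,S_l)\neq0$. So $r=0$.

Give $\Phi$ the grading which is trivial away from the supports of the twists. As a graded symplectomorphism, it is isotopic to a shift $[d]$. Let $k$ be either $l$ or an index with $n_k\ne0$. By Theorem~\ref{thm:floer}\eqref{i:shift}, the graded spheres $S_k[(1-n)n_k]$ and $S_k[d]$ are Hamiltonian isotopic. As $HF^*(S_k,S_k)$ is nonzero and finite-dimensional, this forces $(1-n)n_k=d$. Taking $k=l$ gives $d=0$, and then all $n_k$ vanish. This proves \eqref{i:wreath}.

The manifold $X$ is simply connected and of real dimension at least $6$. By a theorem of Sullivan, \cite{Sul77}, the group $\pi_0\Diff(X)$ is commensurable up to finite kernel with an arithmetic group; see also \cite{KRW20}. Abelian subgroups of $\mathrm{GL}_r(\bZ)$ are finitely generated, so the same holds for $\pi_0\Diff(X)$. Thus the free abelian group on the $\tau_k$ has finitely generated image in $\pi_0\Diff(X)$, and the kernel has infinite rank.
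\end{proof}

\subsection{Non-commuting twists}
To prove the last assertion, we construct a sphere which meets $S$ essentially but misses almost all of the spheres $S_k$.

\begin{lemma}\label{lem:second-thimble}
There is an admissible thimble $D_0'\subset E_0$ which meets $D_0$ transversely in a single point, lying outside $\pi_0^{-1}(N)$, and whose boundary circle $V_0'$ is parallel to $V_0$.
\end{lemma}

\begin{proof}
Draw the paths $\gamma_1,\dots,\gamma_{12}$ as a fan, ordered from left to right, with the common initial segment at the bottom. Recall that $D_0$ is the thimble of $\gamma_4$. For $i\in\{5,7\}$, let $\gamma^{(i)}$ be the following embedded path. It runs along the common segment, leaves to the left of $\gamma_1$, passes above $\Delta_1$ and $\Delta_2$, and descends between $\gamma_2$ and $\gamma_3$. It then moves to the right, crossing $\gamma_3,\dots,\gamma_{i-1}$ transversely once each, and follows $\gamma_i$ to $p_i$.

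Let $D^{(i)}$ be its thimble. Apart from the common segment, $\gamma^{(i)}$ meets $\gamma_4$ in one point. Over that point, $D^{(i)}$ and $D_0$ are straight circles in the classes $b$ and $a$, so they meet once, transversely.

The boundary circle of $D^{(i)}$ is obtained from that of $\gamma_i$ by applying the holonomy around $p_2$ and then the holonomy around $p_1$, both in the same direction. Let $\mathsf{T}_a$ and $\mathsf{T}_b$ be the transvections along $a$ and $b$. Since $a\cdot b=\pm1$, both $\mathsf{T}_b\mathsf{T}_a$ and $\mathsf{T}_b^{-1}\mathsf{T}_a^{-1}$ map $b$ to $\pm a$. So the boundary circle of $D^{(i)}$ is parallel to $V_0$.

The boundary circles of $\gamma_5$ and $\gamma_7$ are distinct. Otherwise the two thimbles, with their common part removed, would form a sphere of self-intersection $-2$ and area zero. This sphere misses a fibre, so its class would be a nonzero element of $F^\perp$ on which $\kappa_0$ vanishes. Hence the boundary circles of $D^{(5)}$ and $D^{(7)}$ are distinct as well, and one of them is disjoint from $V_0$. Let $D_0'$ be the corresponding thimble. It misses $D_0$ over the common segment.
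\end{proof}

\noindent
Set $S':=S(D_0',D_1,\dots,D_m)$, and let $e_0$ be the point of $D_0\cap D_0'$. Then $g_0$ vanishes near $e_0$, and
\[S\cap S'=\{e_0\}\times\{P(0,h_1,\dots,h_m)=0\}.\]
By the argument of Lemma~\ref{lem:sphere}, this is a sphere of dimension $2m-1=n-2$. The intersection is clean because $D_0$ and $D_0'$ are transverse. The next argument is a simple instance of the estimates used by Keating in \cite{Kea14}.

\begin{proposition}\label{prop:noncommuting}
If $n\geq5$, then $\tau_S$ and $\tau_{S'}$ do not commute in $G$.
\end{proposition}

\begin{proof}
Set $Y:=\tau_S(S')$. By \eqref{eq:clean}, the space $HF^*(S,S')\otimes HF^*(S',S)$ has dimension $4$, and its degrees differ from each other by $0$, $n-2$ or $2n-4$. None of these numbers equals $n$, since $n$ is odd. The two degrees of $HF^*(S',S')$ differ by $n$. A homogeneous map between these two spaces thus has rank at most $1$. Theorem~\ref{thm:floer}\eqref{i:les}, with $L=S$ and $L_0=L_1=S'$, gives
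\[\dim HF^*(Y,S')\geq(4-1)+(2-1)=4.\]

Suppose that the two twists commute. Then $\tau_{S'}(Y)$ is Hamiltonian isotopic to $\tau_S\tau_{S'}(S')=Y$, so $HF^*(\tau_{S'}(Y),Y)$ has dimension $2$. Theorem~\ref{thm:floer}\eqref{i:les}, with $L=S'$ and $L_0=L_1=Y$, gives
\[\big(\dim HF^*(Y,S')\big)^2\le\dim HF^*(\tau_{S'}(Y),Y)+\dim HF^*(Y,Y)=4.\]
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mcg}\eqref{i:rf}]
There is at most one $k$ with $V_0+kt_0=V_0'$. By Lemma~\ref{lem:disjoint}, the sphere $S_k$ is therefore disjoint from $S'$ for all but finitely many $k$. For these $k$ we have
\begin{equation}\label{eq:commute}
[\Psi^k\tau_S\Psi^{-k},\tau_{S'}]=1\quad\text{in }G.
\end{equation}

We conclude by Gruenberg's argument for wreath products, \cite{Gru57}. Let $H\subset G$ be generated by $\Psi$, $\tau_S$ and $\tau_{S'}$. A homomorphism from $H$ to a finite group kills $\Psi^k$ for infinitely many $k$. By \eqref{eq:commute}, it then kills $[\tau_S,\tau_{S'}]$. This commutator is nontrivial by Proposition~\ref{prop:noncommuting}, so $H$ is not residually finite. Finitely generated linear groups are residually finite by Mal'cev's theorem, so $G$ is not linear.
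\end{proof}

\begin{thebibliography}{FOOO09}

\bibitem[BLM83]{BLM83} J.~Birman, A.~Lubotzky and J.~McCarthy, \emph{Abelian and solvable subgroups of the mapping class groups}, Duke Math. J. \textbf{50} (1983).

\bibitem[BS24]{BS24} F.~Bro\'ci\'c and E.~Shelukhin, \emph{A counterexample to Lagrangian Poincar\'e recurrence in dimension greater than four}, preprint (2024).

\bibitem[Cle83]{Cle83} H.~Clemens, \emph{Homological equivalence, modulo algebraic equivalence, is not finitely generated}, Publ. Math. IH\'ES \textbf{58} (1983).

\bibitem[FP13]{FP13} J.~Fine and D.~Panov, \emph{The diversity of symplectic Calabi--Yau $6$-manifolds}, J. Topol. \textbf{6} (2013).

\bibitem[FOOO09]{FOOO09} K.~Fukaya, Y.-G.~Oh, H.~Ohta and K.~Ono, \emph{Lagrangian intersection Floer theory: anomaly and obstruction}, AMS/IP Stud. Adv. Math. \textbf{46}, 2009.

\bibitem[GP21]{GP21} S.~Ganatra and D.~Pomerleano, \emph{A Log PSS morphism with applications to Lagrangian embeddings}, J. Topol. \textbf{14} (2021).

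\bibitem[GS99]{GS99} R.~Gompf and A.~Stipsicz, \emph{$4$-manifolds and Kirby calculus}, Grad. Stud. Math. \textbf{20}, AMS, 1999.

\bibitem[GW00]{GW00} M.~Gross and P.~M.~H.~Wilson, \emph{Large complex structure limits of K3 surfaces}, J. Differential Geom. \textbf{55} (2000).

\bibitem[Gro74]{Gro74} E.~Grossman, \emph{On the residual finiteness of certain mapping class groups}, J. London Math. Soc. (2) \textbf{9} (1974).

\bibitem[Gru57]{Gru57} K.~Gruenberg, \emph{Residual properties of infinite soluble groups}, Proc. London Math. Soc. (3) \textbf{7} (1957).

\bibitem[HH25]{HH25} A.~Hirschi and K.~Hugtenburg, \emph{Open-closed Deligne--Mumford field theories: geometric foundations}, arXiv:2501.04687.

\bibitem[HH26]{HH26} A.~Hirschi and K.~Hugtenburg, \emph{Open-closed Deligne--Mumford field theories: construction}, arXiv:2605.03521.

\bibitem[Kea14]{Kea14} A.~Keating, \emph{Dehn twists and free subgroups of symplectic mapping class groups}, J. Topol. \textbf{7} (2014).

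\bibitem[KRW20]{KRW20} M.~Krannich and O.~Randal-Williams, \emph{Mapping class groups of simply connected high-dimensional manifolds need not be arithmetic}, C. R. Math. Acad. Sci. Paris \textbf{358} (2020).

\bibitem[MR20]{MR20} C.~Y.~Mak and H.~Ruddat, \emph{Tropically constructed Lagrangians in mirror quintic threefolds}, Forum Math. Sigma \textbf{8} (2020).

\bibitem[Oh11]{Oh11} Y.-G.~Oh, \emph{Seidel's long exact sequence on Calabi--Yau manifolds}, Kyoto J. Math. \textbf{51} (2011).

\bibitem[Po\'z99]{Poz99} M.~Po\'zniak, \emph{Floer homology, Novikov rings and clean intersections}, Northern California Symplectic Geometry Seminar, Amer. Math. Soc. Transl. Ser. 2 \textbf{196}, 1999.

\bibitem[Sch24]{Sch24} J.~Schmitz, \emph{A counterexample to Lagrangian Poincar\'e recurrence in dimension four}, preprint (2024).

\bibitem[Sch88]{Sch88} C.~Schoen, \emph{On fiber products of rational elliptic surfaces with section}, Math. Z. \textbf{197} (1988).

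\bibitem[Sei00]{Sei00} P.~Seidel, \emph{Graded Lagrangian submanifolds}, Bull. Soc. Math. France \textbf{128} (2000).

\bibitem[Sei08]{Sei08} P.~Seidel, \emph{Fukaya categories and Picard--Lefschetz theory}, EMS, 2008.

\bibitem[Sei14]{Sei14} P.~Seidel, \emph{Disjoinable Lagrangian spheres and dilations}, Invent. Math. \textbf{197} (2014).

\bibitem[SS20]{SS20} N.~Sheridan and I.~Smith, \emph{Symplectic topology of K3 surfaces via mirror symmetry}, J. Amer. Math. Soc. \textbf{33} (2020).

\bibitem[Smi15]{Smi15} I.~Smith, \emph{A symplectic prolegomenon}, Bull. Amer. Math. Soc. \textbf{52} (2015).

\bibitem[ST03]{ST03} I.~Smith and R.~Thomas, \emph{Symplectic surgeries from singularities}, Turkish J. Math. \textbf{27} (2003).

\bibitem[STY02]{STY02} I.~Smith, R.~Thomas and S.-T.~Yau, \emph{Symplectic conifold transitions}, J. Differential Geom. \textbf{62} (2002).

\bibitem[Sul77]{Sul77} D.~Sullivan, \emph{Infinitesimal computations in topology}, Publ. Math. IH\'ES \textbf{47} (1977).

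\end{thebibliography}

\end{document}
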